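# A non-Gaussian scaling limit for the critical conservative fractional $\Phi^4$ dynamics on $\mathbb T^3$

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the Cahn–Hilliard dynamics of the critical fractional $\Phi^4$ model on $\mathbb T^3$, in contact with a reservoir on one plane, at small fixed lattice coupling and for $s$ slightly above $3/4$. We prove that the dynamic critical exponent is exactly $2+2s$, as predicted by Halperin, Hohenberg and Ma. Every subsequential scaling limit is a reversible Markov process with continuous paths, is non-Gaussian at all scales, and has unrenormalised noise. The main ingredient is a multiscale Poincaré inequality which holds uniformly at criticality when gradients are measured in a Sobolev norm of small positive order.

## 1. Introduction

We study the large scale behaviour of the critical fractional $\Phi^4$ model under the Langevin dynamics

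$$\partial_\tau\varphi=-\mathcal K_\varepsilon\big((-\Delta_\varepsilon)^s\varphi+\lambda\,\varepsilon^{3-4s}\varphi^3+C_\varepsilon\varphi\big)+\sqrt{2\mathcal K_\varepsilon}\,\xi_\varepsilon\qquad\text{on }\ \mathbb R\times\mathbb T^3_\varepsilon. \tag{1.1}$$

Here $\mathbb T^3_\varepsilon=\varepsilon\mathbb Z^3/\mathbb Z^3$ with $1/\varepsilon$ an odd integer, $\Delta_\varepsilon$ is the discrete Laplacian, $\xi_\varepsilon$ is a discrete space-time white noise, $\lambda>0$ and $s>3/4$. The mobility $\mathcal K_\varepsilon$ is a positive symmetric operator, on which the invariant measure does not depend.

With $\mathcal K_\varepsilon=1$ and a bounded coupling constant, this would be a discretisation of the subcritical equation treated in [EW24, DGR23]. In (1.1) the coupling constant diverges: we observe a lattice model with fixed coupling $\lambda$ at distances $1/\varepsilon$. We place the model in its critical window by choosing $C_\varepsilon$ so that, in equilibrium,

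$$\operatorname{Var}\Big(\int\varphi\Big)=1. \tag{1.2}$$

Our main example of a mobility is

$$\mathcal K_\varepsilon=-\Delta_\varepsilon+\varepsilon^{-1}\mathbf 1_{\{x_1=0\}}. \tag{1.3}$$

This is the Cahn–Hilliard dynamics, or Model B of [HH77]. It conserves the field except on one plane, where it is coupled to a reservoir.

More generally, we identify lattice functions with their trigonometric interpolations, and say that $\mathcal K_\varepsilon$ has *order* $b\in(0,1]$ if

- $\mathcal K_\varepsilon\asymp(1-\Delta_\varepsilon)^b$ as quadratic forms, uniformly in $\varepsilon$;
- for each trigonometric polynomial $f$, $\mathcal K_\varepsilon f$ converges in $H^{-b}(\mathbb T^3)$ to a limit $\mathcal Kf$.

By the one-dimensional Poincaré and trace inequalities, (1.3) has order $1$. Another example is $(1-\Delta_\varepsilon)^b$.

Fix a smooth $f\geq0$, supported in the ball of radius $1/4$ and equal to $1$ on the ball of radius $1/8$. Let $f_r=r^{-3/2}f((\cdot-x_0)/r)$, with an arbitrary centre $x_0$. A *cylinder function* is a function $\Phi=\zeta(\varphi(\psi_1),\dots,\varphi(\psi_n))$, where the $\psi_i$ are trigonometric polynomials and $\zeta\in C^2$ has bounded first and second derivatives. Our main result is the following.

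**Theorem 1.1.** *Fix $b\in(0,1]$. There is $\eta_0>0$ such that the following holds whenever $\kappa:=2s-3/2>0$, $\lambda>0$ and $\lambda+\kappa\leq\eta_0$. Let $\mathcal K_\varepsilon$ have order $b$, let $\varphi_\varepsilon$ be the stationary solution of (1.1)–(1.2), and set $z=2s+2b$.*

*i. The spectral gap of (1.1) is bounded above and below uniformly in $\varepsilon$. For $C\varepsilon\leq r\leq1$ and $\tau>0$,*

$$1-C\,\frac{\tau}{r^z}\leq\operatorname{Corr}\big(\varphi_\varepsilon(\tau,f_r),\varphi_\varepsilon(0,f_r)\big)\leq C\Big(\frac{r^z}{\tau}\Big)^{1/12}. \tag{1.4}$$

*ii. The family $(\varphi_\varepsilon)$ is tight in $C(\mathbb R;H^{-3}(\mathbb T^3))$. Every limit point $\varphi$ is a stationary reversible Markov process with a spectral gap. On cylinder functions its Dirichlet form is*

$$\lim_{\tau\downarrow0}\frac1{2\tau}\,\mathbb E\big|\Phi(\varphi_\tau)-\Phi(\varphi_0)\big|^2=\mathbb E\,\langle D\Phi,\mathcal KD\Phi\rangle. \tag{1.5}$$

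*iii. Every limit point is non-Gaussian at all scales. For all $r\in(0,1]$,*

$$\mathbb E\,\varphi_0(f_r)^2\asymp r^{2s},\qquad 3\big(\mathbb E\,\varphi_0(f_r)^2\big)^2-\mathbb E\,\varphi_0(f_r)^4\gtrsim\min\{\lambda,\kappa\}\,r^{4s}. \tag{1.6}$$

For (1.3), one unit of $\tau$ is $\varepsilon^{-(2+2s)}$ units of lattice time. Part (i) is then the prediction of [HHM74] that a conserved field has dynamic exponent $4$ minus the anomalous dimension, the latter being $2-2s$ here. The bound (1.4) is uniform in $x_0$, so it also applies arbitrarily far from the reservoir in lattice units. Identity (1.5) says that the noise survives the limit with its original strength. By (1.6), and in contrast to solutions of subcritical equations, the limit does not become Gaussian when one zooms in.

The theorem has three limitations. It requires $\kappa$ and $\lambda$ to be small. We do not prove that the limit point is unique, and so we do not claim exact self-similarity. Finally, the lower bound on $\mathcal K_\varepsilon$ is essential to the proof: we use the reservoir to control the zero mode, and we do not cover $b=0$, where the noise is expected to be renormalised.

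The dynamic $\Phi^4$ model is expected to connect a Gaussian fixed point at small scales with a non-Gaussian one at large scales; see [Hai18]. The small scale side is described by regularity structures [Hai14], with a priori bounds throughout the subcritical regime in [CMW23, DGR23, EW24]. On the large scale side, the static fixed point for $s$ near $3/4$ was constructed in [BMS03], and static exponents were computed in [Sla18]. For $s\leq3/4$, reflection positive models of this kind have only Gaussian static scaling limits [Pan23].

Less is known about the dynamics. The non-Gaussian limits of Ising–Kac dynamics in [MW17, GMW23] are weak coupling limits, and they solve subcritical equations. The scaling limit obtained at fixed coupling for a critical SPDE in [CMT25] is Gaussian. Relaxation times at or near critical points were estimated in [LS12, BB20, BD24], and sharp bounds for conservative dynamics under strong mixing go back to [LY93]. We are not aware of an earlier non-Gaussian Markovian scaling limit for a critical lattice spin dynamics at fixed coupling below the upper critical dimension.

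Our proof uses the range of the interaction as the scale parameter, an idea we take from Hutchcroft's work on long-range percolation [Hut25]. This keeps the measures at all scales ferromagnetic. In Section 2 we close the resulting hierarchy for the cumulants using their signs [Shl86], in the spirit of the skeleton inequalities of [BFS83].

In Section 3 we combine stochastic localisation [Eld13, BBD24] with the correlation inequality of [DSS23], following [BD24]. The process that we estimate is a Jacobian of the kind studied for transport maps in [MS24, She22]. Bounding its operator norm loses a power of $\varepsilon$. The new point is that its small scale fluctuations average out in every negative Sobolev norm, which removes this loss. In Section 4 we deduce Theorem 1.1. Appendix A states the results we use from the literature.

### 1.1. Notation

We work in lattice units: $L=1/\varepsilon$ is large, $\Lambda=(\mathbb Z/L\mathbb Z)^3$, $\phi_x=\varepsilon^{3/2-s}\varphi(\varepsilon x)$ and $\nu=\varepsilon^{2s}C_\varepsilon$. The invariant measure is $\mu\propto e^{-H}\,d\phi$, where

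$$H(\phi)=\tfrac12\,\phi\cdot\big((-\Delta)^s+\nu\big)\phi+\tfrac\lambda4\sum_x\phi_x^4.$$

We write $|w|$ for the Euclidean norm on $\mathbb R^\Lambda$, $|w|_\beta=|(1-L^2\Delta)^{\beta/2}w|$, and $1_x$ for the basis vectors. The symbol of $-\Delta$ is $\omega(p)\asymp|p|^2$, and $\int_p$ is the normalised sum over momenta.

For a function $\psi$ on $\mathbb T^3$ let $\psi^\varepsilon(x)=\varepsilon^{3/2}\psi(\varepsilon x)$. Then $\varphi(\psi)=L^{-s}\psi^\varepsilon\cdot\phi$ and $\langle DF,\psi\rangle=L^s\,\nabla F\cdot\psi^\varepsilon$. The semigroup of (1.1) is $P_\tau$, and its Dirichlet form is

$$\mathcal E(F)=L^{2s}\,\mathbb E[\nabla F\cdot\mathcal K_\varepsilon\nabla F]\asymp L^{2s}\,\mathbb E|\nabla F|_b^2. \tag{1.7}$$

We write $\|\cdot\|$ for the $L^2$ norm of a random variable. We set $\eta=\lambda+\kappa$ and assume $s\leq4/5$. Implicit constants do not depend on $L$, $s$ or $\lambda$, and in Section 2 those not involving $f$ are numerical.

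## 2. Flow of the Invariant Measure

### 2.1. Definition of the flow

For $t>0$ define

$$\rho_t=\frac{t^{-s}}{\Gamma(1-s)},\qquad k_t=-\dot\rho_t=\frac{s\rho_t}t,\qquad K_t=k_te^{t\Delta},\qquad R_t=\int_t^\infty K_u\,du.$$

Bochner's formula $(-\Delta)^s=\int_0^\infty(k_u-K_u)\,du$ gives

$$(-\Delta)^s+R_t=\rho_t+A_t,\qquad A_t=\int_0^t(k_u-K_u)\,du.$$

The matrix $A_t$ has non-positive off-diagonal entries and zero row sums. Hence

$$\mu_t^h\propto\exp\big(-H(\phi)-\tfrac12\phi\cdot R_t\phi+h\cdot\phi\big)\,d\phi$$

is a ferromagnet in the external field $h\in\mathbb R^\Lambda$, and $\mu_\infty^0=\mu$. Its interaction has range $r_t=(1+t)^{1/2}$. We set $q_t=e^{t\Delta}(0,0)$. This is the largest entry of $e^{t\Delta}$, it decreases in $t$, and $q_t\asymp r_t^{-3}$ for $t\leq L^2$.

For even $n$, let $S_{n,t}$ be $(-1)^{n/2-1}$ times the $n$-th cumulant of $\mu_t^0$. It is non-negative and increasing in $t$ by Theorem A.2. Let $\chi_{n,t}$ be its sum over all arguments but one, and put

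$$G_t=S_{2,t},\qquad\chi_t=\chi_{2,t},\qquad\ell_t=\chi_{4,t}/\chi_t^4,\qquad g_t=q_t\,\ell_t\,\chi_t^2.$$

Condition (1.2) reads $\chi_\infty=L^{2s}$. We often omit the index $t$.

The function $W=\log\int e^{-H-\phi\cdot R_t\phi/2+h\cdot\phi}d\phi$ satisfies $\dot W=\frac12(\operatorname{tr}K\nabla^2W+\nabla W\cdot K\nabla W)$. Differentiating at $h=0$ gives, for $|I|=n$,

$$\dot S_n(x_I)=\frac12\sum_{y,y'}K(y,y')\Big[\sum_{\substack{J\subset I\\|J|\text{ odd}}}S_{|J|+1}(x_J,y)\,S_{n-|J|+1}(x_{I\setminus J},y')-S_{n+2}(x_I,y,y')\Big]. \tag{2.1}$$

Summing, we obtain

$$\begin{aligned}\dot\chi&=k\chi^2-E_2,&\dot\chi_6&=6k\chi\chi_6+10k\chi_4^2-E_6,\\ \dot\chi_4&=4k\chi\chi_4-E_4,&\dot\chi_8&=8k\chi\chi_8+56k\chi_4\chi_6-E_8,\end{aligned} \tag{2.2}$$

where $0\leq E_n\leq\frac12kq\chi_{n+2}$. In particular $E_2\leq\frac12k\chi^2g$. We write

$$U(u,t)=\exp\int_u^tk_v\chi_v\,dv.$$

For fixed $L$, as $t\downarrow0$,

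$$\chi_t^{-1}-\rho_t\to\nu,\qquad\ell_t\to6\lambda,\qquad\chi_6/\chi^6+\chi_8/\chi^8=O(t^s), \tag{2.3}$$

and a fraction $O(t)$ of the mass of $S_2$ and of $S_4$ lies off the diagonal. To see this, rescale $\phi$ by $\rho_t^{1/2}$. The cumulants become smooth functions of $\lambda\rho_t^{-2}\geq0$, $\nu\rho_t^{-1}$ and $\rho_t^{-1}A_t=O(t)$. The $n$-th one vanishes to order $n/2-1$ in the first parameter, and it is diagonal when $A_t=0$.

### 2.2. Bounds along the flow

**Theorem 2.1.** *Let $\eta$ be small and $\chi_\infty=L^{2s}$. Then $\nu\gtrsim-1$, and $\frac16\leq\rho_t\chi_t\leq2$ for $t\leq L^2$. Moreover, with $\delta=C\eta$, for $0<u\leq t\leq L^2$,*

$$U(u,t)\lesssim\frac{\chi_t}{\chi_u}\Big(\frac{r_t}{r_u}\Big)^\delta, \tag{2.4}$$

$$\sum_xe^{c|x|/r_t}G_t(0,x)\lesssim\chi_t,\qquad\sum_x|x|^2G_t(0,x)\lesssim t\chi_t, \tag{2.5}$$

$$\sum_{x,y,y'}|x|^2S_{4,t}(0,x,y,y')\lesssim t\chi_{4,t},\qquad\ell_t\,r_t^{2\kappa}\gtrsim\min\{\lambda,\kappa\}. \tag{2.6}$$

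The main step is the following lemma, whose proof we postpone to Section 2.3.

**Lemma 2.2.** *Let $\eta$ be small, $\nu\in\mathbb R$ and $T\leq L^2$. If $\frac16\leq\rho_t\chi_t\leq2$ on $(0,T]$, then (2.4)–(2.6) hold on $(0,T]$, and $g_t\lesssim\eta\min\{1,t^{2s}\}$ there.*

**Proof of Theorem 2.1.** By (2.2),

$$0\leq\partial_t(\chi_t^{-1}-\rho_t)=E_2/\chi^2\leq kg. \tag{2.7}$$

For $t\leq L^2$ this gives $\chi_t^{-1}\leq L^{-2s}+\rho_t\leq6\rho_t$, since $1\leq\Gamma(1-s)\leq5$.

Suppose that $\sup_{t\leq L^2}\rho_t\chi_t>2$. By (2.3) and its proof, this supremum is continuous in $\nu$. It is at most $1$ for $\nu\geq0$, by the Brascamp–Lieb inequality. So it equals $2$ for some $\nu'>\nu$, and is then attained at some $T>0$.

For this $\nu'$ we have $\chi_{L^2}\leq L^{2s}$ by monotonicity, so $T<L^2$. By (2.7), $\rho_t\chi_t\geq1$ on $(0,T]$. Lemma 2.2 therefore applies, and at $t=T$ it gives

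$$t\,\partial_t\log(\rho\chi)=s\big(2(1-O(\eta))-1\big)>0.$$

This contradicts the maximality at $T$.

We can thus apply Lemma 2.2 with $T=L^2$. Finally, (2.3) and (2.7) give $\nu\geq-\rho_1-\int_0^1kg\gtrsim-1$. $\square$

Since $q_u\leq q_{L^2}$ and $\chi_u\leq L^{2s}$ for $u\geq L^2$, we also have

$$U(L^2,\infty)\leq e,\qquad\int_t^\infty k_uq_u\chi_u^2\,du\lesssim t^{s-3/2}\quad(1\leq t\leq L^2). \tag{2.8}$$

**Corollary 2.3.** *The bounds (1.6) hold under $\mu$ for $C\varepsilon\leq r\leq1$.*

**Proof.** Let $w=f_r^\varepsilon$, so that $|w|\asymp1$ and $\sum_xw_x\asymp(rL)^{3/2}$. Let $t=c(rL)^2\geq1$.

By (2.1), $\dot G\leq kq\chi^2$ entrywise. Hence $G_t\leq G_\infty\leq G_t+Ct^{s-3/2}$ by (2.8), and $w\cdot G_\infty w\lesssim(rL)^{2s}$.

For $c$ small, (2.5) and (2.6) show that at least half of the mass of $G_t(x,\cdot)$ and of $S_{4,t}(x,\cdot,\cdot,\cdot)$ lies within distance $rL/16$ of $x$. So $w\cdot G_\infty w\gtrsim\chi_t\asymp(rL)^{2s}$. Since $S_{4,\infty}\geq S_{4,t}\geq0$, minus the fourth cumulant of $w\cdot\phi$ is at least

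$$c\,(rL)^{-3}\chi_{4,t}\gtrsim\min\{\lambda,\kappa\}\,(rL)^{-3-2\kappa+8s}=\min\{\lambda,\kappa\}\,(rL)^{4s}.$$

It remains to use $\varphi(f_r)=L^{-s}w\cdot\phi$. $\square$

### 2.3. Proof of Lemma 2.2

*Step 1. (Higher cumulants)* Set $g'=E_4/(k\chi\chi_4)$. Fix a small numerical constant $\eta_1$, and let $T'\leq T$ be the largest time such that $g+g'\leq\eta_1$ on $(0,T']$. By (2.3), $T'>0$. In Steps 1–3 we take $u\leq t\leq T'$, and implicit constants do not depend on $\eta_1$.

We have $\chi_t\asymp t^s$ and $c/t\leq k\chi\leq2/t$. By (2.2),

$$U(u,t)\leq\frac{\chi_t}{\chi_u}\exp\int_u^tg_v\frac{dv}v\leq\frac{\chi_t}{\chi_u}\Big(\frac tu\Big)^{\eta_1},\qquad\frac{t|\dot\ell|}\ell\leq4(g+g')\leq4\eta_1. \tag{2.9}$$

Below we solve several linear differential inequalities by variation of constants, starting from $t=0$. In each case the boundary term vanishes by (2.3), the off-diagonal bound stated after it, and (2.9).

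Dropping $E_6$ in (2.2) gives

$$\chi_{6,t}\leq10\int_0^tU(u,t)^6k_u\chi_{4,u}^2\,du\lesssim\chi_t^6\ell_t^2\int_0^t\Big(\frac tu\Big)^{14\eta_1}\chi_u\frac{du}u\lesssim\frac{\chi_{4,t}^2}{\chi_t}. \tag{2.10}$$

Dropping $E_8$ gives in the same way $\chi_8\lesssim\chi_4^3/\chi^2$. Therefore

$$g'\lesssim g,\qquad E_6\lesssim kg\chi_4^2. \tag{2.11}$$

*Step 2. (Spatial decay)* Fix $t$ and $0<a\leq c/r_t$. For a kernel $J\geq0$ let $J^a=\sum_x\cosh(ax_1)J(0,x)$, with $|x_1|<L/2$. This quantity is submultiplicative under convolution of kernels that are even in $x_1$. Also $K_u^a\leq k_u(1+Cua^2)$ for $u\leq t$.

The last term in (2.1) is non-positive, so $\partial_u(G^a-\chi)\leq K^a(G^a)^2-k\chi^2$. As long as $G^a\leq1.1\,\chi$, this gives

$$\partial_u(G^a-\chi)\leq2.1\,k\chi\,(G^a-\chi)+Ca^2\chi.$$

Since $1.1\,s+2.1\,\eta_1<1$, we obtain

$$G_u^a-\chi_u\lesssim a^2\int_0^uU(v,u)^{2.1}\chi_v\,dv\lesssim a^2u\chi_u.$$

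For $c$ small the condition $G^a\leq1.1\,\chi$ thus persists up to time $t$. This proves (2.5), the second bound following as $a\downarrow0$.

Let $\mathsf m$ be the first sum in (2.6). By (2.1) and (2.5), $\dot{\mathsf m}\leq4k\chi\,\mathsf m+C\chi_4$. Hence $\mathsf m\lesssim\int_0^tU(u,t)^4\chi_{4,u}\,du\lesssim t\chi_4$.

*Step 3. (The quartic coupling)* For $n=4,6$ let $\hat S_n(p)=\sum e^{ip\cdot x_2}S_n(0,x_2,\dots,x_n)$. These functions are real, and $|\hat S_n|\leq\chi_n$. By Step 2, $\hat S_4(p)\geq\chi_4/2$ when $t|p|^2\leq c$. Equation (2.1) gives

$$\partial_t\hat S_4=(2\hat K\hat G+2k\chi)\hat S_4+O(E_4),$$

$$\partial_t\hat S_6=(2\hat K\hat G+4k\chi)\hat S_6+4k\chi_4\hat S_4+6\hat K\hat S_4^2+O(E_6).$$

The coefficients $4$ and $6$ count the splittings of six points into two triples which keep the momenta $\pm p$ together, respectively separate them.

Put $Q=\hat S_6-4\chi_4\hat S_4/\chi$. The term $4k\chi_4\hat S_4$ cancels in its derivative, and (2.11) gives

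$$\dot Q=(2\hat K\hat G+4k\chi)Q+6\hat K\hat S_4^2+O(kg\chi_4^2).$$

We have $0\leq\hat K\hat G\leq k\chi$. We bound the contribution of the error as in (2.10), and keep the positive term only on $[t/2,t]$. This gives

$$Q(p)\geq\big(c\,\mathbf 1_{\{t|p|^2\leq c\}}-C\eta_1\big)\,\chi_4^2/\chi.$$

Next, $E_2=\frac12\int_p\hat K\hat S_4$ and $E_4=\frac12\int_p\hat K\hat S_6$. So (2.2) gives the identity

$$\dot\ell=-\frac1{2\chi^4}\int_p\hat KQ.$$

Here $\int_p\hat K=kq$, while $\int_p\hat K\,\mathbf 1_{\{t|p|^2\leq c\}}\gtrsim kq$ because $t\leq L^2$. Choosing $\eta_1$ small, and using (2.9) and (2.11) for the lower bound, we conclude that

$$-Cg\leq t\dot\ell/\ell\leq-cg. \tag{2.12}$$

*Step 4. (Closing the estimates)* Let $\gamma=\ell\,r_t^{2\kappa}$. Then $g\asymp\gamma\,(t/(1+t))^{2s}$. By (2.12), $\gamma\asymp\lambda$ for $t\leq1$, and for $t\geq1$,

$$\kappa/2-C\gamma\leq t\dot\gamma/\gamma\leq\kappa-c\gamma.$$

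Hence $\min\{\lambda,\kappa\}\lesssim\gamma\lesssim\eta$. In particular $g+g'\lesssim\eta$, so $T'=T$ when $\eta$ is small. The bound on $g$ and (2.6) follow, and (2.4) follows from the first inequality in (2.9). $\square$

## 3. Multiscale Poincaré Inequality

From now on $\chi_\infty=L^{2s}$, and $\eta_0$ is so small that $\delta\leq b/20$.

Let $\phi\sim\mu$, and let $B$ be an independent Brownian motion in $\mathbb R^\Lambda$. Define

$$h_t=R_t\phi+\int_t^\infty K_u^{1/2}\,dB_u,\qquad\mathcal F_t=\sigma(h_u:u\geq t).$$

Given $\mathcal F_t$, the field $\phi$ has law $\mu_t^{h_t}$. We denote the covariance and the third cumulant of $\mu_t^h$ by $\Sigma_t^h$ and $\Theta_t^h$, and omit $h$ when $h=h_t$. For a function $F$ of $\phi$ we set

$$F_t=\mathbb E[F\mid\mathcal F_t],\qquad v_t(F)=\operatorname{Cov}(F,\phi\mid\mathcal F_t).$$

In all martingale statements, $t$ runs from $\infty$ down to $0$. The main result of this section is the following.

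**Theorem 3.1.** *For $\beta\in\{b/4,b\}$ and $t\leq L^2$,*

$$\|F-F_t\|^2\lesssim t^s\,\mathbb E|\nabla F|_\beta^2,\qquad\operatorname{Var}F\lesssim L^{2s}\,\mathbb E|\nabla F|_\beta^2.$$

The proof represents $v_t(F)$ through $\nabla F$. Let $t\in(0,\infty]$, and let $y$ be a bounded $\mathcal F_t$-measurable vector. For $u\leq t$ define $y_u$ and $M_u$ by

$$\partial_uy_u=-K_u\Sigma_uy_u,\qquad y_t=y,\qquad M_u=\Sigma_uy_u. \tag{3.1}$$

By Theorem A.1, $K_u\Sigma_u$ has non-negative entries, with row and column sums at most $k_u\chi_u$. So $|y_u|\leq U(u,t)|y|$, and for $t\leq L^2$ the bound (2.4) gives

$$|M_u|\leq\chi_u|y_u|\lesssim(r_t/r_u)^\delta\chi_t|y|. \tag{3.2}$$

**Lemma 3.2.** *The process $M$ is a bounded martingale with $dM_u=\Theta_u(\cdot,y_u,dN_u)$, where $N$ is the martingale of Appendix A. For $0<u\leq t$, its limit $M_0$ satisfies*

$$\mathbb E[y\cdot v_t(F)]=\mathbb E[y_u\cdot v_u(F)]=\mathbb E[\nabla F\cdot M_0]. \tag{3.3}$$

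The increments of $M$ are local, uniformly in the field. To state this, partition $\Lambda$ into boxes $\Lambda_i$ with sides of order $r_t$. Let $d(i,j)$ be their distance in units of $r_t$, and let $|w|_{(i)}$ be the Euclidean norm of $w$ on $\Lambda_i$.

**Lemma 3.3.** *For $t\leq L^2$ and all $h,w,y\in\mathbb R^\Lambda$,*

$$|\Theta_t^h(w,y,\cdot)|^2\lesssim\chi_t^3\min\{1,t^s\}\sum_{i,j}e^{-c\,d(i,j)}\,|w|_{(i)}^2\,|y|_{(j)}^2.$$

This locality allows us to remove the factor $(r_t/r_u)^\delta$ from (3.2).

**Lemma 3.4.** *For $\beta\in\{b/4,b\}$ and $t\leq L^2$,*

$$\mathbb E\,|M_0-\Sigma_ty|_{-\beta}^2\lesssim(r_t/L)^{2\beta}\,\chi_t^2\,\mathbb E|y|^2.$$

We prove these lemmas in Section 3.1.

**Proof of Theorem 3.1.** By density we may take $F\in C_c^\infty$. For $t\leq L^2$, Lemma 3.4 and $|\Sigma_ty|\leq\chi_t|y|$ give $\mathbb E|M_0|_{-\beta}^2\lesssim\chi_t^2\,\mathbb E|y|^2$. For $t>L^2$ the same bound follows by applying this to $y_{L^2}$ and using (2.8).

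Taking $y=v_t(F)$ in (3.3), we obtain

$$\mathbb E|v_t(F)|^2\lesssim\chi_t^2\,\mathbb E|\nabla F|_\beta^2.$$

By (A.2), $\|F-F_t\|^2\leq\int_0^tk_u\,\mathbb E|v_u(F)|^2\,du$. The result follows, since $\int_0^tk\chi^2\lesssim t^s$ for $t\leq L^2$ and $\int_{L^2}^\infty k\chi^2\leq L^{2s}$. $\square$

### 3.1. Proof of Lemmas

**Proof of Lemma 3.2.** Take $F$ smooth, with $F$ and $\nabla F$ of polynomial growth. The general case follows by density. Apply Itô's formula and (A.2) to

$$v_u(F)=\mathbb E[F\phi\mid\mathcal F_u]-F_u\,\mathbb E[\phi\mid\mathcal F_u].$$

This shows that $v_u(F)+\int_u^\infty\Sigma_{u'}K_{u'}v_{u'}(F)\,du'$ is a martingale. By (3.1), so is $y_u\cdot v_u(F)$.

For $F=\phi_x$ this says that $M$ is a martingale, and its differential has the stated form because $\nabla_h\Sigma^h=\Theta^h$. For fixed $L$ it is bounded, by (3.2) and (2.8).

It remains to let $u\downarrow0$ at fixed $L$. From $y_u=y+\int_u^tK_{u'}M_{u'}\,du'$ we get $y_u/\rho_u\to M_0$ boundedly. Integration by parts under $\mu_u^{h_u}$ gives

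$$\mathbb E[\nabla F\mid\mathcal F_u]=\operatorname{Cov}\big(F,(\rho_u+A_u+\nu)\phi+\lambda\phi^3\mid\mathcal F_u\big).$$

Since $h_u/\rho_u\to\phi$, the left-hand side tends to $\nabla F$ in $L^1$, and the conditional covariances of $F$ with $\phi$ and $\phi^3$ tend to zero. Hence $\rho_uv_u(F)\to\nabla F$ in $L^1$, which proves (3.3). $\square$

**Proof of Lemma 3.3.** Let $w_1,w_2,w_3$ be unit vectors supported in $\Lambda_i,\Lambda_j,\Lambda_l$, and put

$$\sigma(a)=w_1\cdot\Sigma_t^{h+aw_3}w_2,\qquad a\in\mathbb R.$$

By Theorem A.1 and (2.5), $|\sigma|\lesssim\chi e^{-c\,d(i,j)}$. The derivative $\sigma''$ is a fourth cumulant, so $|\sigma''|\lesssim\chi^2$ by (A.1). Landau's inequality $|\sigma'|^2\leq2\sup|\sigma|\sup|\sigma''|$ and the symmetry of $\Theta$ give

$$|\Theta_t^h(w_1,w_2,w_3)|\lesssim\chi^{3/2}e^{-c\operatorname{diam}\{i,j,l\}}. \tag{3.4}$$

We improve this when $t$ is so small that $\rho_t+\nu\geq\rho_t/2$. By Theorem 2.1 this holds for $t\leq c$. Let $m$ be the mean of $\mu_t^h$, and set

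$$\tilde\phi=\phi-m,\qquad Y=(w_1\cdot\tilde\phi)(w_2\cdot\tilde\phi),\qquad X_x=\operatorname{Cov}(\phi_x,Y).$$

The mean of $\partial_xY$ vanishes, so integration by parts gives

$$(\rho_t+\nu+3\lambda m_x^2)X_x+(A_tX)_x=-\lambda\operatorname{Cov}(3m_x\tilde\phi_x^2+\tilde\phi_x^3,\,Y).$$

By (A.1) the right-hand side is $O(\lambda|m_x|\chi^2+\lambda\chi^{5/2})$. At a site where $|X_x|$ is maximal, $X_x(A_tX)_x\geq0$. Hence $\max_x|X_x|\lesssim\chi^{5/2}$.

The boxes have bounded size for such $t$, so $|\Theta_t^h(w_1,w_2,w_3)|\lesssim\chi^{5/2}$. Taking the geometric mean with (3.4), we see that for all $t\leq L^2$ the bound (3.4) holds with an additional factor $\min\{1,t^{s/2}\}$. The lemma follows by decomposing $w$ and $y$ into boxes, applying Cauchy–Schwarz in $(i,j)$, and summing over $l$. $\square$

**Proof of Lemma 3.4.** Let $\vartheta\in[1,L^2]$ and $w^x=e^{\vartheta\Delta/2}1_x$. For each box at scale $u$,

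$$\sum_x|w^x|_{(i)}^2=|\Lambda_i|\,q_\vartheta\lesssim(r_u/r_\vartheta)^3.$$

By Lemmas 3.2 and 3.3 and by (3.2), the quadratic variation of $e^{\vartheta\Delta/2}M$, summed over $x$, has density at most

$$k_u\sum_x|\Theta_u(w^x,y_u,\cdot)|^2\lesssim\frac{\min\{1,u^s\}}u\Big(\frac{r_u}{r_\vartheta}\Big)^3\Big(\frac{r_t}{r_u}\Big)^{2\delta}\chi_t^2|y|^2.$$

We integrate this over $u\leq\min\{\vartheta,t\}$. If $\vartheta<t$, we bound $M_\vartheta-M_t$ by (3.2). This gives

$$\mathbb E\big|e^{\vartheta\Delta/2}(M_0-M_t)\big|^2\lesssim\chi_t^2\,\mathbb E|y|^2\times\begin{cases}(r_t/r_\vartheta)^{2\delta}&\text{if }\vartheta\leq t,\\(r_t/r_\vartheta)^3&\text{if }\vartheta\geq t.\end{cases}$$

Finally,

$$(1+L^2\omega)^{-\beta}\lesssim\sum_\vartheta(r_\vartheta/L)^{2\beta}e^{-\vartheta\omega},$$

where the sum runs over the values $\vartheta=4^{-j}L^2\geq1$, $j\geq0$. Since $2\delta<2\beta<3$, the resulting sums over $\vartheta$ are geometric and bounded by $C(r_t/L)^{2\beta}$. $\square$

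## 4. Scaling Limit

### 4.1. Small scales estimates

We need three consequences of Section 3, which are proved in Section 4.3. The first says that a function of bounded energy is close to a continuous function of the macroscopic field. This will give the Markov property.

**Lemma 4.1.** *Let $\vartheta\in(0,1]$ and $|F|\leq1$. There is $\tilde F:H^{-3}(\mathbb T^3)\to[-1,1]$, with a Lipschitz constant bounded in terms of $\vartheta$ only, such that*

$$\|F-\tilde F(\varphi)\|^2\lesssim\vartheta^s\,\mathcal E(F).$$

The second is a substitute for integration by parts in smooth directions. It shows that no energy is lost to small scales.

**Lemma 4.2.** *Let $\psi$ be a real trigonometric polynomial and $\theta>0$. There is $C_{\theta,\psi}$ such that, for all large $L$ and all $F$,*

$$\big|\mathbb E\langle DF,\psi\rangle\big|\leq\theta\,\mathcal E(F)^{1/2}+C_{\theta,\psi}\|F\|.$$

The third gives decorrelation at each scale.

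**Lemma 4.3.** *For $C\varepsilon\leq r\leq1$, $1\leq\sigma\leq1/r$ and $\tau>0$, the correlation in (1.4) is at most*

$$C\sigma^{s-3/2}+C\sigma^{2s+b}(r^z/\tau)^{1/2}.$$

### 4.2. Passage to the limit

**Proof of Theorem 1.1.** *Step 1. (Relaxation)* By Theorem 3.1 and (1.7), $\operatorname{Var}F\lesssim\mathcal E(F)$. The function $F=\int\varphi$ has variance $1$ and bounded energy. So the spectral gap is of order one.

For $X=\varphi(f_r)$ we have $\operatorname{Var}X\asymp r^{2s}$ by Corollary 2.3, and $\mathcal E(X)\lesssim r^{-2b}$. The lower bound in (1.4) follows from

$$\operatorname{Var}X-\operatorname{Cov}(P_\tau X,X)\leq\tau\,\mathcal E(X).$$

For the upper bound we may assume $\tau\geq r^z$. Set $\sigma=(\tau/r^z)^{1/8}$. If $\sigma\leq1/r$, apply Lemma 4.3, using $3/2-s\geq0.7$ and $2s+b\leq2.6$. Otherwise $r^{-z}\leq\tau$ because $z\leq4$, and the bound follows from the spectral gap. This proves (i).

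*Step 2. (Tightness and non-Gaussianity)* By (A.1) and $\chi_\infty=L^{2s}$, the variables $\varphi_\varepsilon(0,\psi)$ are sub-Gaussian with variance at most $|\psi^\varepsilon|^2$.

By reversibility, $\varphi_\varepsilon(\tau,\psi)-\varphi_\varepsilon(0,\psi)$ is half the difference of its forward and backward martingale parts [LZ88]. Both are Gaussian with variance $2\tau\langle\psi,\mathcal K_\varepsilon\psi\rangle$. The increment therefore has $L^4$ norm at most $C\tau^{1/2}\|\psi\|_{H^b}$.

Summing over Fourier modes gives Kolmogorov's criterion in $H^{-11/4}$, and hence tightness in $C(\mathbb R;H^{-3})$. Let $\varphi$ be the limit along a subsequence. It is stationary and reversible. Moments converge by the sub-Gaussian bound, so Corollary 2.3 gives (iii).

*Step 3. (Markov property)* Let $\Phi:H^{-3}\to[-1,1]$ be continuous and let $\tau>0$. The function $F_\varepsilon=P_\tau\Phi$ is bounded by $1$, and $\mathcal E(F_\varepsilon)\leq1/\tau$.

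Fix $\vartheta$, and let $\tilde F_\varepsilon$ be given by Lemma 4.1. By the Arzelà–Ascoli theorem, along a further subsequence $\tilde F_\varepsilon$ converges uniformly on compact sets to a Lipschitz function $\Psi$. By tightness,

$$\limsup_{\varepsilon\to0}\|P_\tau\Phi-\Psi(\varphi_\varepsilon(0))\|\lesssim(\vartheta^s/\tau)^{1/2}.$$

Let $Z$ be a bounded continuous function of the process at finitely many non-positive times. Using the Markov property of $\varphi_\varepsilon$ and passing to the limit, we obtain

$$\big|\mathbb E[Z\,(\Phi(\varphi_\tau)-\Psi(\varphi_0))]\big|\lesssim(\vartheta^s/\tau)^{1/2}\|Z\|.$$

Thus $\mathbb E[\Phi(\varphi_\tau)\mid\varphi_{\tau'},\,\tau'\leq0]$ lies within $C(\vartheta^s/\tau)^{1/2}$ of a function of $\varphi_0$ in $L^2$. As $\vartheta$ is arbitrary, it is itself a function of $\varphi_0$. So $\varphi$ is a Markov process.

The inequality $\operatorname{Cov}(\Phi(\varphi_\tau),\Phi(\varphi_0))\leq e^{-c\tau}\operatorname{Var}\Phi(\varphi_0)$ passes to the limit, which gives the spectral gap.

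*Step 4. (The Dirichlet form)* Let $\Phi=\zeta(\varphi(\psi_1),\dots,\varphi(\psi_n))$ be a cylinder function, and write $\zeta_i$ for $\partial_i\zeta$ evaluated at the same arguments. As $\varepsilon\to0$, $\mathcal E(\Phi)$ tends to the right-hand side of (1.5). For any $F$,

$$\mathcal E(\Phi,F)=\sum_i\mathbb E\big[\zeta_i\,\langle DF,\mathcal K_\varepsilon\psi_i\rangle\big].$$

Given $\theta>0$, choose trigonometric polynomials $\psi_i'$ within $\theta$ of $\mathcal K\psi_i$ in $H^{-b}$. For small $\varepsilon$, replacing $\mathcal K_\varepsilon\psi_i$ by $\psi_i'$ costs at most $C\theta\,\mathcal E(F)^{1/2}$. Now write

$$\zeta_i\langle DF,\psi_i'\rangle=\langle D(\zeta_iF),\psi_i'\rangle-F\,\langle D\zeta_i,\psi_i'\rangle.$$

Since $\mathcal E(\zeta_iF)\lesssim\mathcal E(F)+\|F\|^2$, Lemma 4.2 gives

$$|\mathcal E(\Phi,F)|\leq C\theta\,\mathcal E(F)^{1/2}+C_\theta\|F\|.$$

Take $F=\Phi-P_\tau\Phi$. By the spectral theorem, $\mathcal E(F)\leq\mathcal E(\Phi)$ and $\|F\|^2\leq\tau\,\mathcal E(\Phi)$. Using the spectral theorem once more,

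$$\mathcal E(\Phi)\geq\frac1{2\tau}\,\mathbb E\big|\Phi(\varphi_\varepsilon(\tau))-\Phi(\varphi_\varepsilon(0))\big|^2\geq\mathcal E(\Phi,P_\tau\Phi)\geq\mathcal E(\Phi)-C\theta-C_\theta\sqrt\tau.$$

Letting $\varepsilon\to0$, then $\tau\to0$, and then $\theta\to0$ proves (1.5). $\square$

### 4.3. Proof of Lemmas

**Proof of Lemma 4.1.** Let $t=\vartheta L^2$ and $\tilde F=\mathbb E[F_t\mid\phi]$. By Jensen's inequality and Theorem 3.1,

$$\|F-\tilde F\|^2\leq\|F-F_t\|^2\lesssim\vartheta^s\,\mathcal E(F).$$

The variable $F_t$ is a function of $h_t$ bounded by $1$. Given $\phi$, the vector $h_t$ is Gaussian with mean $R_t\phi$ and covariance $R_t$. The total variation bound between two such Gaussians gives

$$|\tilde F(\phi)-\tilde F(\phi')|\leq|R_t^{1/2}(\phi-\phi')|.$$

Since $\hat R_t(p)\leq\rho_te^{-t\omega(p)}\lesssim\vartheta^{-s}L^{-2s}e^{-c\vartheta|Lp|^2}$, the right-hand side is at most $C_\vartheta\|\varphi-\varphi'\|_{H^{-3}}$. We extend $\tilde F$ to $H^{-3}$ with the same bounds. $\square$

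**Proof of Lemma 4.2.** We may assume that $w=\psi^\varepsilon$ is a real Fourier mode of norm one and momentum $p$. Let $\varrho>0$ be small, choose $t$ with $r_t=\varrho L$, and apply (3.1) with $y=w$. We show that $M_0$ is close to a deterministic multiple of $w$.

*Step 1. (The mean)* The matrix $\mathbb E\Sigma_t$ is a convolution with an even kernel lying between $0$ and $G_t$. Let $Z(\cdot)$ be its symbol.

Apply (3.1) from time $\infty$ to the constant vector $1$. The solution satisfies $0\leq y_t\leq U(t,\infty)$ pointwise. The martingale property of $M$ then gives $\chi_\infty\leq U(t,\infty)Z(0)$. Hence $Z(0)\gtrsim\varrho^\delta\chi_t$, by (2.4) and (2.8).

By (2.5), $Z(0)-Z(p)\lesssim t|p|^2\chi_t\leq C_\psi\varrho^2\chi_t$. So for small $\varrho$,

$$Z:=Z(p)\gtrsim\varrho^\delta\chi_t. \tag{4.1}$$

*Step 2. (The fluctuations)* Let $w'$ be any real Fourier mode of norm one, and set $X(h)=w'\cdot\Sigma_t^hw$. There are $O(\varrho^{-3})$ boxes, and on each of them both modes have squared norm $O(\varrho^3)$. Lemma 3.3 therefore gives

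$$\sup_h|\nabla_hX|^2\lesssim\chi_t^3\varrho^3.$$

By the Gaussian Poincaré inequality, $\operatorname{Var}(X(h_t)\mid\phi)\lesssim\chi_t^2\varrho^3$.

The function $\bar X=\mathbb E[X(h_t)\mid\phi]$ has gradient $R_t\,\mathbb E[\nabla_hX\mid\phi]$, so $|\nabla\bar X|_\beta^2\lesssim\rho_t^2\chi_t^3\varrho^{3-2\beta}$. Theorem 3.1 with $\beta=b/4$ gives $\operatorname{Var}\bar X\lesssim\chi_t^2\varrho^{3-2s-b/2}$. Altogether,

$$\operatorname{Var}X(h_t)\lesssim\chi_t^2\varrho^{1/2}.$$

We sum this over the $O(\varrho^{-1/4})$ modes $w'$ with momentum at most $\varrho^{-1/12}/L$. For the remaining modes we use $|\Sigma_tw-Zw|\leq2\chi_t$ and the weight in the norm $|\cdot|_{-b}$. Together with Lemma 3.4 this yields

$$\mathbb E|M_0-Zw|_{-b}^2\lesssim\varrho^{b/6}\chi_t^2. \tag{4.2}$$

*Step 3. (Conclusion)* By (3.3),

$$\big|\mathbb E[\nabla F\cdot M_0]\big|=\big|\mathbb E[w\cdot v_t(F)]\big|\leq\chi_t^{1/2}\|F\|.$$

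Combining this with (4.1), (4.2) and (1.7), we obtain

$$L^s\big|\mathbb E[\nabla F\cdot w]\big|\lesssim\varrho^{-s-\delta}\|F\|+\varrho^{b/12-\delta}\,\mathcal E(F)^{1/2}.$$

Since $\delta\leq b/20$, it remains to choose $\varrho$ small. $\square$

**Proof of Lemma 4.3.** Let $w=f_r^\varepsilon$, $X=w\cdot\phi$, $F=P_\tau X$ and $t=(\sigma rL)^2$. We have $\|X\|\asymp(rL)^s$ by Corollary 2.3. Also $\|F\|\leq\|X\|$ and $\mathcal E(F)\leq\|X\|^2/\tau$. Applying (3.3) with $y=w$ gives

$$\operatorname{Cov}(F,X)=\operatorname{Cov}(F,X_t)+\mathbb E[\nabla F\cdot M_0]. \tag{4.3}$$

For the first term, note that $\sum_x|(\Sigma_uw)_x|\lesssim\chi_u(rL)^{3/2}$. By (A.2) and (2.8),

$$\|X_t\|^2=\int_t^\infty\mathbb E[\Sigma_uw\cdot K_u\Sigma_uw]\,du\lesssim(rL)^3t^{s-3/2}\asymp\sigma^{2s-3}\|X\|^2.$$

For the second term, the same bound shows that the coefficients of $\Sigma_tw$ in the orthonormal Fourier basis are $O(\chi_tr^{3/2})$. We use this for $|p|\leq1/(rL)$, and $|\Sigma_tw|\lesssim\chi_t$ for the other momenta. Since $2b<3$, this gives $|\Sigma_tw|_{-b}\lesssim r^b\chi_t$. With Lemma 3.4 we get

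$$\mathbb E|M_0|_{-b}^2\lesssim(\sigma r)^{2b}\chi_t^2.$$

By (1.7), the last term in (4.3) is therefore bounded by

$$C\,L^{-s}\|X\|\,\tau^{-1/2}(\sigma r)^b(\sigma rL)^{2s}\asymp\sigma^{2s+b}(r^z/\tau)^{1/2}\|X\|^2.\qquad\square$$

## Appendix A. Correlation Inequalities and Localisation

Consider a measure on $\mathbb R^\Lambda$ with density proportional to

$$\exp\Big(-\tfrac12\phi\cdot A\phi-\tfrac\lambda4\sum_x\phi_x^4+h\cdot\phi\Big),$$

where $\lambda>0$ and $A$ is symmetric with non-positive off-diagonal entries. The following two theorems are proved for the Ising model in the cited papers. They extend to these measures by the approximation of [SG73], in which the diagonal of $A$ is also produced by pair interactions.

**Theorem A.1.** ([DSS23]; see also [BD24, Section 2]) *For every $h\in\mathbb R^\Lambda$ the covariance satisfies $0\leq\Sigma^h(x,y)\leq\Sigma^0(x,y)$ for all $x,y$.*

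**Theorem A.2.** ([Shl86], [CJN23, Theorem 1]) *Let $h=0$ and let $n$ be even. Then $(-1)^{n/2-1}$ times the joint cumulant of $\phi_{x_1},\dots,\phi_{x_n}$ is non-negative, and it is non-increasing in each entry of $A$. The points $x_i$ need not be distinct.*

Theorem A.1 implies that $\Sigma_t^h$ has operator norm at most $\chi_t$ for every $h$. Integrating twice along a line of external fields gives

$$\log\mathbb E_{\mu_t^h}\,e^{w\cdot(\phi-m)}\leq\tfrac12\chi_t|w|^2, \tag{A.1}$$

where $m$ is the mean of $\mu_t^h$.

We also use the standard formulas of stochastic localisation [Eld13, BBD24], which follow from Girsanov's theorem and Itô's formula. Given $\mathcal F_t$, the field $\phi$ has law $\mu_t^{h_t}$. As $t$ decreases,

$$N_t=h_t-\int_t^\infty K_u\,\mathbb E[\phi\mid\mathcal F_u]\,du$$

is a continuous martingale with bracket $K_t\,|dt|$. For $F$ of polynomial growth,

$$dF_t=v_t(F)\cdot dN_t,\qquad F_\infty=\mathbb EF,\qquad\lim_{t\downarrow0}F_t=F. \tag{A.2}$$
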